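\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\er}{\mathbb R}
\newcommand{\cc}{\mathfrak c}
\newcommand{\bA}{\mathbb A}
\newcommand{\RR}{\mathcal R}
\newcommand{\kk}{\varkappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esup}{ess\,sup}

\title[The critical ellipticity ratio]{The critical ellipticity ratio in Schauder theory\\ is the square of a logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49N60, 35J60}
\keywords{Regularity, Schauder estimates, Ellipticity ratio}

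\begin{document}
\maketitle

\begin{abstract}
When the ellipticity ratio is all that is known about an integrand, its critical growth rate for Schauder theory is $(\alpha\log|z|)^2$, where $\alpha$ is the H\"older exponent of the coefficients. No power of the gradient is admissible.
\end{abstract}
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}
In this paper we determine, up to a dimensional constant, how fast the ellipticity ratio of a variational integral can grow before Schauder theory breaks down. The ratio is our only structural hypothesis. No growth condition is imposed on the integrand or on the single eigenvalues of its Hessian. The model to keep in mind is
\begin{equation}\label{model}
w\mapsto\int_\Omega \cc(x)\,G(\bA(x)Dw)\dd x,\qquad \Omega\subset\er^n,\quad n\ge2,
\end{equation}
where $G$ is convex, and the positive function $\cc$ and the invertible matrix $\bA$ are of class $C^{0,\alpha}$. A change of variables of class $C^{1,\alpha}$ produces \eqref{model} from the basic case
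\begin{equation}\label{product}
w\mapsto\int_\Omega \cc(x)\,G(Dw)\dd x .
\end{equation}
These integrals are called nonuniformly elliptic when the ellipticity ratio
\[
\RR_G(z):=\frac{\text{largest eigenvalue of }D^2G(z)}{\text{smallest eigenvalue of }D^2G(z)}
\]
is unbounded as $|z|\to\infty$. The question is whether minimizers still have H\"older continuous gradient.

For bounded ratio the answer is positive; see \cite{GG} and, for very general growth, \cite{HO1,HO2}. The nonuniformly elliptic case was opened by De Filippis \& Mingione \cite{DM1,DM2}. They work in Marcellini's framework \cite{Ma} and prove Schauder estimates when, for $|z|\ge1$,
\begin{equation}\label{pq}
|z|^{p-2}\,\mathbb I\lesssim D^2G(z)\lesssim|z|^{q-2}\,\mathbb I,\qquad \frac qp<1+\frac\alpha n .
\end{equation}
Counterparts at nearly linear growth are in \cite{DM3,DDP,DDH}. Since \eqref{pq} implies
\begin{equation}\label{power}
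\RR_G(z)\lesssim|z|^{q-p},
\end{equation}
it is usually read as the optimal growth rate of the ratio. This reading leaves two points open. First, \eqref{pq} says much more than \eqref{power}, as it ties each eigenvalue to prescribed functions of $|z|$. Bounds of this kind are also used in \cite{BM,DDH}. Second, the examples showing that \eqref{pq} cannot be improved \cite{ELM,FMM,BDS} are double phase integrals, whose pointwise ratio is bounded. They test the dependence on $x$, not the growth of the ratio. As far as we know, hypotheses on the ratio alone have been studied only when it is bounded, notably in \cite{GM,MM}. For the role of the quadratic rate in autonomous problems see \cite{DF}.

We show that \eqref{power} is not sufficient, however small $q-p$ is and even if $G$ has $(p,q)$-growth. The true threshold is
\begin{equation}\label{rate}
\RR_G(z)\approx(\alpha\log|z|)^2 .
\end{equation}

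\subsection{Results}
We consider functionals
\begin{equation}\label{fun}
\mathcal F(w,\Omega):=\int_\Omega F(x,Dw)\dd x ,
\end{equation}
where $F\colon\Omega\times\er^n\to[0,\infty)$ is continuous and
\begin{equation}\label{ass}
\begin{cases}
F(x,\cdot)\in C^2(\er^n),\qquad \partial_{zz}F(x,z)>0,\qquad F(x,0)=0,\\[1mm]
F(y,z)\le F(x,(1+\omega)z)\quad\text{whenever }\ \omega:=L|x-y|^\alpha(1+|z|)^\gamma\le1 .
\end{cases}
\end{equation}
Here $0\le\gamma<\alpha\le1\le L$. The second line is our H\"older condition. Convexity gives $(1+\omega)F(x,z)\le F(x,(1+\omega)z)$, so the condition holds for \eqref{product} with $\gamma=0$, and for double phase integrands with $\gamma=q-p$. It holds locally for \eqref{model} as soon as $\RR_G(z)\lesssim(1+|z|)^{2\gamma}$; see Remark \ref{modelok}. We set
\[
\RR_F(t):=\sup\{\RR_{F(x,\cdot)}(z)\colon x\in\Omega,\ |z|\le t\}.
\]
\begin{definition}
A function $u\in W^{1,1}_\loc(\Omega)$ is a \emph{minimizer} of $\mathcal F$ if, for every ball $B\Subset\Omega$, $\mathcal F(u,B)$ is finite and $\mathcal F(u,B)\le\mathcal F(w,B)$ for all $w\in u+W^{1,1}_0(B)$.
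\end{definition}

\begin{theorem}[Below the critical rate]\label{t1}
There is $c_*\equiv c_*(n)>0$ with the following property. Assume \eqref{ass} and
\begin{equation}\label{below}
\liminf_{t\to\infty}\frac{\sqrt{\RR_F(t)}}{\log t}<c_*(\alpha-\gamma).
\end{equation}
Let $u$ be a locally bounded minimizer of $\mathcal F$. Then
\begin{itemize}
\item $u$ is locally Lipschitz continuous.
\item {\rm(Schauder)} If moreover $\alpha<1$, $\partial_{zz}F$ is continuous, and $\partial_zF(\cdot,z)\in C^{0,\alpha}$ locally uniformly in $z$, then $u\in C^{1,\alpha}_\loc(\Omega)$.
\end{itemize}
\end{theorem}

No symmetry, doubling or superlinear growth is required. Among radial integrands, \eqref{below} admits $G(z)\approx|z|\log|z|$, $G(z)\approx\exp(\log^s|z|)$ for $1<s<3$, and some integrands with linear growth. For nondegenerate double phase integrals Theorem \ref{t1} gives the ranges $q<p+\alpha$ and $q<1+\alpha$ of \cite{CM,DDP}. The next result shows that \eqref{below} is sharp.

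\begin{theorem}[Above the critical rate]\label{t2}
Let $n\ge2$ and $\alpha\in(0,1)$. There are a smooth even function $G\ge0$ with $G(0)=0$ and $D^2G>0$, and coefficients $\cc,\bA\in C^{0,\alpha}$ on a ball, uniformly close to $1$ and $\mathbb I$, such that \eqref{model} has a H\"older continuous minimizer $u$ which is not locally Lipschitz. For some $1<p<q<\infty$ we have $|z|^p\lesssim G(z)\lesssim|z|^q$ for $|z|\ge1$, and $u\in W^{1,q}$. Either one of the following can be arranged:
\begin{itemize}
\item[\rm(i)] $\displaystyle\limsup_{|z|\to\infty}\sqrt{\RR_G(z)}/\log|z|\le c^*\alpha$, where $c^*\equiv c^*(n,\alpha)$, and $c^*$ depends only on $n$ when $\alpha\le1/2$.
\item[\rm(ii)] $G(z)=|z|^{2+o(1)}$ and $\RR_G(z)=|z|^{o(1)}$ as $|z|\to\infty$.
\end{itemize}
\end{theorem}

In case (ii) the integrand has $(p,q)$-growth and satisfies \eqref{power} for all $p<2<q$. The Lavrentiev phenomenon plays no role, since $u\in W^{1,q}$. Theorems \ref{t1} and \ref{t2} combine into an exact criterion.

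\begin{corollary}\label{cor}
Fix $n\ge2$ and $0<\gamma<\alpha<1$, and let $\RR\colon[0,\infty)\to[1,\infty)$ be nondecreasing. The following are equivalent.
\begin{itemize}
\item[\rm(a)] For every $F$ satisfying \eqref{ass} and $\RR_F\lesssim\RR$, locally bounded minimizers of $\mathcal F$ are locally Lipschitz.
\item[\rm(b)] $\displaystyle\liminf_{t\to\infty}\RR(t)/\log^2t=0$.
\end{itemize}
\end{corollary}

The power $2$ of the logarithm is already critical for the product model \eqref{product} with a polynomial coefficient.

\begin{theorem}[The product model]\label{t3}
Let $n\ge2$, and let $\RR\colon[0,\infty)\to[1,\infty)$ be nondecreasing with
\begin{equation}\label{osgood}
\int_1^\infty\frac{\dd t}{t\sqrt{\RR(t)}}<\infty ,
\end{equation}
for instance $\RR(t)=\log^{2+\eps}(e+t)$. There is a smooth $G\ge0$ with $G(0)=0$, $D^2G>0$ and $\RR_G(z)\lesssim\RR(|z|)$, such that $\int(1+x_1^2)G(Dw)\dd x$ has a minimizer in $C^{0,1/2}_\loc(\er^n)$ which is not locally Lipschitz.
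\end{theorem}

Theorem \ref{t1} follows from an estimate which is also new for uniformly elliptic integrals. It identifies the dependence of the interior gradient bound on the ratio.

\begin{theorem}[The sharp constant]\label{t4}
Let $F$ satisfy \eqref{ass}$_1$ on a ball $B_\varrho$. Let $N\ge1$, $R\in(0,\infty]$, $\alpha\in(0,1]$, and assume that
\begin{equation}\label{ass4}
\RR_{F(x,\cdot)}(z)\le N,\qquad F(y,z)\le F\big(x,(1+|x-y|^\alpha\varrho^{-\alpha})z\big)
\end{equation}
for $|z|\le R$ and $x,y\in B_\varrho$ with $|x-y|\le\varrho$. Then every bounded minimizer satisfies
\begin{equation}\label{est}
\|Du\|_{L^\infty(B_{\varrho/2})}\le\exp\Big(\frac{\bar c\sqrt N}{\alpha}\Big)\,\frac1\varrho\osc_{B_\varrho}u,\qquad \bar c\equiv\bar c(n),
\end{equation}
provided the right-hand side does not exceed $R$.
\end{theorem}

By Theorem \ref{t2}, the order $\sqrt N/\alpha$ of the exponent cannot be lowered; see Remark \ref{last}.

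\subsection{A proof road map}
The main steps are as follows.
\begin{itemize}
\item \emph{Almost flat pieces are short.} A bound on the ratio does not prevent the graph of $G$ from being nearly affine along long segments. We show that a segment on which it is affine to precision $e^{-\tau}$ can increase $|z|$ by a factor $e^{cN/\tau}$ at most (Lemma \ref{flat}). The reason is that, in logarithmic polar coordinates, the Legendre transform of $G$ yields a supersolution of the telegraph equation with speed $N^{-1/2}$. Bounded ratio is known to force quasisymmetry of $DG$ \cite{KM,Ko}, but the rate $N/\tau$ is what decides the threshold.
\item \emph{Distance from Lipschitz functions decays.} If $u$ is $e^{-c\tau}$-close to an $M$-Lipschitz function, then on a smaller ball it is much closer to an $e^{cN/\tau}M$-Lipschitz one (Proposition \ref{decay}). We compare $u$ only with Lipschitz functions, so no growth condition and no approximation of the functional is needed. The argument uses the translation method of \cite{HS}, Lipschitz truncation \cite{AF}, and energy comparison with touching barriers in the spirit of \cite{DS}. Starting from $\tau\approx\sqrt N$ and multiplying $\tau$ by $1+\alpha/c$ at each step gives \eqref{est}.
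\item \emph{Staircases.} For Theorem \ref{t2} we alternate the addition of ``hinges'' with the Legendre transform. Along an axis, the graph of $DG$ becomes a staircase to precision $e^{-\tau}$, while the ratio is only of order $\tau^2$. H\"older coefficients then push the gradient and the flux up the staircase in turns. The hinges are averages of ridge functions against a doubling measure; a related construction of monotone quasiconformal maps is in \cite{KMW}. For Theorem \ref{t3} we insert a new integrand in the one-dimensional mechanism of Giaquinta, Modica \& Sou\v cek \cite{GMS}.
\end{itemize}

\section{Preliminaries}
\subsection{Notation}
By $c\ge1$ we denote a constant depending only on $n$, which may change from line to line. Balls $B_r$ are centred at the origin unless stated otherwise. We write $G^*$ for the Legendre transform of $G$, and $\mathcal M$ for the maximal operator. A function is \emph{axisymmetric} if it is invariant under the orthogonal maps fixing $e_1$. For $u\in L^\infty(B_1)$ and $y\in\overline{B_1}$ we set $u^*(y):=\lim_{r\to0}\esup_{B_r(y)\cap B_1}u$. This function is upper semicontinuous, and $u\le u^*$ a.e.

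\subsection{Basic tools}
The positive definite symmetric matrices with eigenvalue ratio at most $N$ form a convex cone. The bound on the ratio is also preserved by inversion and by restriction of the quadratic form to a subspace. Such a matrix $\mathbb H$ satisfies $|\mathbb H\xi||\xi|\le\sqrt N\,\mathbb H\xi\cdot\xi$. Hence, if $\RR_G\le N$ on a convex set containing $z$ and $\zeta$,
\begin{equation}\label{angle}
|DG(z)-DG(\zeta)|\,|z-\zeta|\le\sqrt N\,(DG(z)-DG(\zeta))\cdot(z-\zeta).
\end{equation}

Next, let $u\in W^{1,1}(B_r(x))$, let $x$ be a Lebesgue point of $u$, and let $g:=(|Du|-M)_+$ on $B_r(x)$. Integration along the rays from $x$ gives
\begin{equation}\label{maxf}
\int_{B_r(x)}\big(|u(y)-u(x)|-M|y-x|\big)_+\dd y\le cr^n\int_{B_r(x)}\frac{g(y)\dd y}{|y-x|^{n-1}}\le cr^{n+1}\mathcal Mg(x).
\end{equation}

Finally, let $W\in C^2([0,\bar w]\times\er)$ satisfy $W_{ww}-W_{\theta\theta}/N\ge k^2W$ with $k>0$, and let $W(0,\cdot)\ge0$ and $W_w(0,\cdot)\ge0$. The Riemann function of this operator is the modified Bessel function $I_0$, which is positive and increasing. All terms in Riemann's representation formula \cite[Chapter V]{CH} are therefore non-negative. Keeping one of them, we get
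\begin{equation}\label{riemann}
W(w,\theta)\ge\frac{\sqrt N}2\int_{|\theta'-\theta|\le w/\sqrt N}I_0\Big(k\sqrt{w^2-N(\theta-\theta')^2}\Big)W_w(0,\theta')\dd\theta' .
\end{equation}
We also recall that $I_0(y)\ge e^y/(c\sqrt{1+y})$ for $y\ge0$.

\section{Convex functions with controlled ratio}
In this section $G\in C^2(\er^n)$ satisfies $D^2G>0$, $G\ge G(0)=0$, and $\RR_G(z)\le N$ for $|z|\le R$. We set
\[
T:=e^{\pi\sqrt N}\ge23,\qquad H_\zeta(\xi):=G(\zeta+\xi)-G(\zeta)-DG(\zeta)\cdot\xi .
\]

\begin{lemma}\label{geo}
\begin{itemize}
\item[\rm(a)] If $|\zeta|+T|\xi|\le R$ and $|\xi'|\ge T|\xi|$, then $H_\zeta(\xi)\le H_\zeta(\xi')$.
\item[\rm(b)] If $|z|\le R/2$, then $|DG(z)||z|\le16T^2G(z)$.
\item[\rm(c)] If $|z'|\le R$, $\omega\in(0,1]$ and $2\sqrt N|z'-z|\le\omega|z'|$, then $G(z')\le G((1+\omega)z)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) By \eqref{angle}, $|DH_\zeta|$ is at most $\sqrt N$ times the radial derivative of $H_\zeta$. So $H_\zeta$ is nondecreasing along the planar spirals of radius $|\xi|e^{\sqrt N\theta}$ issuing from $\xi$. One of them reaches the direction of $\xi'$ with $\theta\le\pi$. From there we continue along the ray.

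(b) Let $\zeta:=(1-1/(4T))z$. For $|\xi|\le|\zeta|/T$, part (a) gives $H_\zeta(\xi)\le H_\zeta(-\zeta)$, that is, $G(\zeta+\xi)\le DG(\zeta)\cdot(\zeta+\xi)$. By \eqref{angle} this is at most $2DG(\zeta)\cdot\zeta$, and by convexity $DG(\zeta)\cdot\zeta\le4TG(z)$. Thus $0\le G\le8TG(z)$ on $B_{|z|/(2T)}(z)$, and the claim follows by convexity.

(c) Convexity and \eqref{angle} give
\[
G((1+\omega)z)-G(z')\ge DG(z')\cdot\big(\omega z'-(1+\omega)(z'-z)\big)\ge0.\qedhere
\]
\end{proof}

\begin{remark}\label{modelok}
Apply (c) with $z'=\bA(y)\xi$ and $z=\bA(x)\xi$. It follows that the integrand in \eqref{model} satisfies \eqref{ass} locally whenever $\RR_G(z)\lesssim(1+|z|)^{2\gamma}$. This covers the examples of Theorem \ref{t2}, for every $\gamma>0$.
\end{remark}

\begin{lemma}[Almost flat pieces are short]\label{flat}
There is an absolute constant $c_0\ge14$ with the following property. Let $R\ge T^3$, $\tau\ge14\sqrt N$, $|\zeta|\le2$ and $S:=\max_{|z|\le4}|DG(z)|$. Then
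\[
H_\zeta(\xi)\ge e^{-\tau}S|\xi|\qquad\text{whenever }\ |\xi|\ge e^{c_0N/\tau}-1 .
\]
\end{lemma}
\begin{proof}
We can assume $S=1$. Since $DG(0)=0$, there is $\xi_1$ with $|\xi_1|\le6$ and $|DH_\zeta(\xi_1)|\ge1/2$. Moving by one unit in the direction of this gradient, and then along a ray, we find $\xi_0$ with
\begin{equation}\label{xi0}
|\xi_0|=7,\qquad H_\zeta(\xi_0)\ge1/2 .
\end{equation}
Suppose that $H_\zeta(\xi)<e^{-\tau}|\xi|$. Let $h$ be the restriction of $H_\zeta$ to a plane through the origin containing $\xi$ and $\xi_0$. Set $s_0:=2e^{-\tau}$, $\bar w:=\tau/2$ and $s_1:=s_0e^{\bar w}$. Our assumption on $\tau$ gives $\bar w\ge\pi\sqrt N$ and $7Ts_1<1/2$.

By Lemma \ref{geo}(a), $h\ge1/2$ on the circle of radius $7T$. Hence, for $|\sigma|\le s_1$, the supremum defining $h^*(\sigma)$ is attained inside this circle. So $h^*$ is of class $C^2$ near $\{|\sigma|\le s_1\}$, with ratio at most $N$ there. With $\nu=(\cos\theta,\sin\theta)$ and $s=s_0e^w$, define
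\[
V(w,\theta):=h^*(s\nu)/s,\qquad 0\le w\le\bar w .
\]
Since $h^*$ is convex and $h^*\ge h^*(0)=0$, we have $V\ge0$ and $V_w\ge0$. A direct computation gives
\[
sD^2h^*\nu\cdot\nu=V_{ww}+V_w,\qquad sD^2h^*\nu^\perp\cdot\nu^\perp=V_{\theta\theta}+V_w+V .
\]
The bound on the ratio yields $V_{\theta\theta}+V\le N(V_{ww}+V_w)$. Therefore $W:=e^{w/2}V$ satisfies
\[
W_{ww}-\frac1NW_{\theta\theta}\ge k^2W,\qquad k:=\sqrt{\frac14+\frac1N}\in\Big[\frac12+\frac1{2N},\frac32\Big].
\]
Moreover $2W_w(0,\theta)\ge V(0,\theta)\ge(\xi\cdot\nu-|\xi|/2)_+$. So the integral of $W_w(0,\cdot)$ over a period is at least $|\xi|/c$. For $|\theta-\theta'|\le\pi$ we have
\[
k\sqrt{\bar w^2-N(\theta-\theta')^2}\ge\frac{\bar w}2+\frac{\bar w}{2N}-\frac{15N}{\bar w}.
\]
Thus \eqref{riemann} gives, for all $\theta$,
\begin{equation}\label{lowV}
V(\bar w,\theta)\ge\frac{|\xi|}c\sqrt{\frac N{\bar w}}\exp\Big(\frac{\bar w}{2N}-\frac{15N}{\bar w}\Big)\ge\frac{|\xi|}c\exp\Big(\frac\tau{8N}-\frac{30N}\tau\Big),
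\end{equation}
with absolute constants.

If $V(\bar w,\cdot)\ge7$ everywhere, then $h^*(\sigma)\ge7|\sigma|$ for $|\sigma|\ge s_1$. This gives $h(\xi_0)\le7s_1<1/2$, contradicting \eqref{xi0}. Hence the last quantity in \eqref{lowV} is less than $7$. With $y:=N/\tau$ we conclude that
\[
|\xi|\le ce^{30y-1/(8y)}\le8cye^{30y}<e^{c_0y}-1
\]
for a suitable $c_0$.
\end{proof}

\section{Decay of the Lipschitz excess}
For a bounded function $u$ on $B_r(x_0)$ and $M>0$ we define
\[
\mathcal E(M,r):=\inf\frac1{Mr|B_r|}\int_{B_r(x_0)}(\psi^+-\psi^-)\dd x .
\]
The infimum is taken over $M$-Lipschitz functions with $\psi^-\le u\le\psi^+$ a.e.\ in $B_r(x_0)$. This quantity is nonincreasing in $M$. We fix $m:=20n^2$.

\begin{proposition}\label{decay}
There are $K,c_1\ge1$, depending only on $n$, with the following property. Let $N\ge1$, $\tau\ge K\sqrt N$, and
\[
\kk:=e^{-\tau},\qquad\delta:=\kk^m,\qquad\eps:=\delta^{n+2}.
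\]
Let $F$ satisfy \eqref{ass}$_1$, let $u\in W^{1,1}\cap L^\infty(B_r(x_0))$ be a minimizer, and set $G:=F(x_0,\cdot)$. Assume that
\begin{equation}\label{close}
\RR_G(z)\le N,\qquad|F(x,z)-G(z)|\le\eps G(z)\qquad\text{for }x\in B_r(x_0),\ |z|\le T^3M .
\end{equation}
Then
\[
\mathcal E(M,r)\le\delta\quad\Longrightarrow\quad\mathcal E\big(e^{c_1N/\tau}M,\kk^2r\big)\le\delta^{1+1/(2n)} .
\]
\end{proposition}

Passing to $u(x_0+rx)/(Mr)$, we can assume that $x_0=0$ and $M=r=1$. We take $K\ge c_0$ so large that $1/\kk$ exceeds $T$ and all the dimensional constants below. We set
\[
S:=\max_{|z|\le4}|DG(z)|,\qquad \ell:=e^{c_0N/\tau}-1\in[\kk,T].
\]

\subsection{Two consequences of \eqref{close}}
\begin{lemma}\label{coer}
For $x\in B_1$, $|\zeta|\le2$ and every $z\in\er^n$,
\[
F(x,z)-G(\zeta)-DG(\zeta)\cdot(z-\zeta)\ge\frac{\kk S}4\big(|z-\zeta|-\ell\big)_+-2T\eps S .
\]
\end{lemma}
\begin{proof}
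Call $f(\xi)$ the left-hand side at $z=\zeta+\xi$. It is convex in $\xi$, and $f(0)\le2\eps S$. Since $G(\zeta+\xi)\le H_\zeta(\xi)+S|\zeta+\xi|$, \eqref{close} gives
\[
f(\xi)\ge(1-\eps)H_\zeta(\xi)-\eps S(2+T)\qquad\text{for }|\xi|\le\ell .
\]
This proves the claim for $|\xi|\le\ell$. For $|\xi|=\ell$, Lemma \ref{flat} gives
\[
f(\xi)-f(0)\ge\kk S\ell/2-\eps S(4+T)\ge\kk S\ell/4 .
\]
So $f$ grows with slope at least $\kk S/4$ along rays beyond $|\xi|=\ell$.
\end{proof}

\begin{lemma}\label{fat}
Let $\phi$ be $\hat M$-Lipschitz with $0<\hat M\le5T$, and let $(u-\phi)_+$ have compact support in $B_1$. Then $h:=\esup(u-\phi)_+$ satisfies
\[
h^{n+1}\le c(T\hat M)^n\int_{B_1}(u-\phi)_+\dd x .
\]
\end{lemma}
\begin{proof}
Let $\lambda:=\max_{|z|\le\hat M}G$. Lemma \ref{geo}(a) and \eqref{close} give $F(x,z)\ge\lambda/2$ for $|z|=T\hat M$. By convexity, $|z|\le T\hat M(1+2F(x,z)/\lambda)$ for all $z$.

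For $k\ge0$ let $E_k:=\{u>\phi+k\}$. Comparison with $\min\{u,\phi+k\}$ gives $\int_{E_k}F(x,Du)\dd x\le2\lambda|E_k|$. Hence $\int_{E_k}|D(u-\phi)|\dd x\le cT\hat M|E_k|$. By the Sobolev inequality,
\[
y(k):=\int_{B_1}(u-\phi-k)_+\dd x\le cT\hat M|E_k|^{1+1/n}=cT\hat M(-y'(k))^{1+1/n}.
\]
Integrating this differential inequality on $(0,h)$ gives the claim.
\end{proof}

\subsection{Proof of Proposition \ref{decay}}
By assumption there are $1$-Lipschitz functions $\psi^\pm$ on $\er^n$ with $\psi^-\le u\le\psi^+$ a.e.\ in $B_1$ and
\begin{equation}\label{start}
\int_{B_1}(\psi^+-\psi^-)\dd x\le c\delta,\qquad\sup_{B_1}(\psi^+-\psi^-)\le c\delta^{1/(n+1)}\le\kk^4 .
\end{equation}

\emph{Step 1: An obstacle problem.} Let $\mu:=1+8\kk\le2$. For $x\in\er^n$ define
\[
\psi_0(x):=\max_{y\in\overline{B_1}}\big(u^*(y)-\mu|x-y|\big),\qquad\Gamma(x):=\psi^+(0)-2\kk+\mu|x|,\qquad\psi:=\max\{\psi_0,\Gamma\}.
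\]
These functions are $\mu$-Lipschitz. We have $\psi_0\le\psi^+$ on $\er^n$, and $\psi^-\le u\le\psi_0$ a.e.\ in $B_1$. Moreover $\Gamma\ge\psi^+$ outside $B_{1/4}$, and $\Gamma\le\psi^-$ on $B_{\kk/3}$ by \eqref{start}. Hence
\begin{equation}\label{psi}
\psi=\Gamma\ \text{ outside }B_{1/4},\qquad\psi^-\le u\le\psi\le\psi^+\ \text{ a.e.\ in }B_{\kk/3}.
\end{equation}
Let $\mathcal C$ be the class of $3$-Lipschitz functions $\phi\le\psi$ on $\er^n$ that equal $\psi$ outside $B_1$. Let $\Phi$ minimize $\int_{B_1}(G(D\phi)-S\phi)\dd x$ in $\mathcal C$. It exists by compactness and is unique by strict convexity.

If $l\le\Gamma$ is affine, then $\max\{\Phi,l\}\in\mathcal C$. By Jensen's inequality this function has smaller energy than $\Phi$ unless $l\le\Phi$. So $\Phi\ge\Gamma$, and $\Phi=\psi$ outside $B_{1/4}$.

For $|h|\le1/2$ let $\Phi_h:=\Phi(\cdot+h)-\mu|h|$. Then $\Phi_h\le\psi$, so $\{\Phi_h>\Phi\}\subset B_{1/4}$. Both $\max\{\Phi,\Phi_h\}$ and $\min\{\Phi,\Phi(\cdot-h)+\mu|h|\}$ belong to $\mathcal C$. By translation invariance their energies add up to twice that of $\Phi$. Uniqueness gives $\Phi_h\le\Phi$, so $\Phi$ is $\mu$-Lipschitz.

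The gradient constraint is therefore inactive, and
\begin{equation}\label{vi}
\int_{B_1}DG(D\Phi)\cdot D\varphi\dd x\ge S\int_{B_1}\varphi\dd x\qquad\text{for }\varphi\in W^{1,1}_0(B_1),\ \varphi\le\psi-\Phi .
\end{equation}
This holds first for Lipschitz $\varphi$, and then by approximation and truncation at $\psi-\Phi$.

\emph{Step 2: $\psi-\Phi\le\delta$.} Suppose that $\psi-\Phi$ has a positive maximum $d_0$ at a point $x_1$. Then $x_1\in B_{1/4}$ and $\psi(x_1)=\psi_0(x_1)$, because $\Phi\ge\Gamma$. Write $\psi_0(x_1)=u^*(x_1+h)-\mu|h|$. Then
\[
\psi^-(x_1)\le\psi_0(x_1)\le\psi^+(x_1)-8\kk|h| ,
\]
so $|h|\le1/8$ by \eqref{start}. Let $\phi:=\Phi(\cdot-h)+\mu|h|$. We have $(u-\phi)_+\le(\psi-\Phi)(\cdot-h)$. Thus $(u-\phi)_+$ is supported in $B_{1/2}$, and its essential supremum is $d_0$.

Let $E:=\{u>\phi\}$. We use, in this order, \eqref{vi} with $\varphi=(u-\phi)_+(\cdot+h)$, Lemma \ref{coer}, the minimality of $u$, and \eqref{close}:
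\begin{align*}
S\int_E(u-\phi)\dd x&\le\int_EDG(D\phi)\cdot(Du-D\phi)\dd x\\
&\le\int_E\big(F(x,Du)-G(D\phi)\big)\dd x+cT\eps S\\
&\le\int_E\big(F(x,D\phi)-G(D\phi)\big)\dd x+cT\eps S\le cT\eps S .
\end{align*}
Lemma \ref{fat} now gives $d_0^{n+1}\le cT^{n+1}\eps\le\delta^{n+1}$.

\emph{Step 3: The gradient is large only on a small set.} On $B_{\kk/3}$ let $v:=\Phi+\delta-u$. By Step 2, \eqref{psi} and \eqref{start},
\[
0\le v\le\psi^+-\psi^-+\delta<\kk^2,\qquad\int_{B_{\kk/3}}v\dd x\le c\delta .
\]
Define
\[
\chi(x):=\min\Big\{\delta\Big(e^{(|x|-\kk/6)_+/\kk^2}-1\Big),\kk^2\Big\}.
\]
Then $\chi=0$ on $B_{\kk/6}$, $\chi=\kk^2$ outside $B_{\kk/4}$, and $|D\chi|\le\kk^{-2}(\chi+\delta)\le2$. So $\varphi:=(v-\chi)_+$ has compact support in $B_{\kk/3}$. On $E:=\{v>\chi\}$ we have $\int_E|D\chi|\dd x\le c\kk^{-2}\delta$.

Comparing $u$ with $u+\varphi$ gives
\[
\int_EF(x,Du)\dd x\le\int_EF(x,D\Phi-D\chi)\dd x\le\int_E\big(G(D\Phi)+S|D\chi|+4\eps S\big)\dd x .
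\]
Testing \eqref{vi} with $-\varphi$ gives
\[
-\int_EDG(D\Phi)\cdot(Du-D\Phi)\dd x\le S\int_E\big(\varphi+|D\chi|\big)\dd x .
\]
We add the two inequalities and apply Lemma \ref{coer} with $\zeta=D\Phi$. On $B_{\kk/6}\setminus E$ we have $v=0$, so $Du=D\Phi$ a.e.\ there. With $M_1:=\mu+\ell$ we obtain
\begin{equation}\label{tail}
\int_{\er^n}g\dd x\le c\kk^{-3}\delta,\qquad g:=(|Du|-M_1)_+\mathbf 1_{B_{\kk/6}} .
\end{equation}

\emph{Step 4: New envelopes.} Let $M_2:=\mu M_1$, so that $2M_2\le5T$. Set
\[
\Psi^+(x):=\max_{y\in\overline{B_1}}\big(u^*(y)-M_2|x-y|\big),
\]
and let $-\Psi^-$ be the same envelope for $-u$. Let $x\in B_{\kk/12}$ be a Lebesgue point of $u$ with $\Psi^+(x)>u(x)$, and let $y$ realize the maximum. Put $d:=(u^*(y)-u(x))/M_2$, so that $d>|x-y|$. By \eqref{start}, $M_2d\le d+\kk^4$, whence $d\le\kk^3$.

The choice of $y$ gives $u\le u^*(y)+M_2|\cdot-y|$ a.e. Therefore, with
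\[
\phi:=u^*(y)-\kk M_2d+2M_2|\cdot-y| ,
\]
the set $E:=\{u>\phi\}$ is contained in $B_{\kk d}(y)$, and $\esup(u-\phi)=\kk M_2d$. Lemma \ref{fat} yields $|E|\ge(\kk d/T)^n/c\ge\kk^{2n}d^n/c$. For $y'\in E$,
\[
u(y')-u(x)-M_1|y'-x|\ge(1-\kk)M_2d-(1+\kk)M_1d\ge\kk d .
\]
Now \eqref{maxf} on $B_{2d}(x)\subset B_{\kk/6}$ gives $\mathcal Mg(x)\ge\kk^{2n+1}/c$.

The same argument applies to $-u$, which minimizes the integral of $F(x,-z)$. By \eqref{tail} and the weak type $(1,1)$ inequality,
\[
X:=|\{\Psi^+>\Psi^-\}\cap B_{\kk/12}|\le c\kk^{-2n-4}\delta .
\]
The function $\Psi^+-\Psi^-$ is non-negative and $2M_2$-Lipschitz, and $X$ is much smaller than $\kk^n$. So $\Psi^+-\Psi^-\le cM_2X^{1/n}$ on $B_{\kk^2}$. Since $m/(2n)=10n\ge6n+7$, we conclude that
\[
\mathcal E(M_2,\kk^2)\le c\kk^{-2(n+1)}X^{1+1/n}\le c\kk^{-6(n+1)}\delta^{1+1/n}\le\delta^{1+1/(2n)} .
\]
Finally, $\kk\le N/\tau$ gives $M_2\le\mu^2e^{c_0N/\tau}\le e^{(c_0+16)N/\tau}$. We take $c_1:=c_0+16$. \qed

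\section{Proof of Theorems \ref{t4} and \ref{t1}}
\subsection{Proof of Theorem \ref{t4}}
By scaling we assume $\varrho=1$, and we can suppose $\osc u>0$. By \eqref{ass4} and Lemma \ref{geo}(b), for $|z|\le R/4$ and $|x-y|\le1$,
\begin{equation}\label{mult}
F(y,z)\le\exp\big(16T^2|x-y|^\alpha\big)F(x,z).
\end{equation}
Fix $x_0\in B_{1/2}$ and set
\[
\theta:=1+\frac{2\alpha}{m(n+2)},\qquad\tau_k:=\theta^kK\sqrt N,\qquad\kk_k:=e^{-\tau_k},\qquad\delta_k:=\kk_k^m .
\]
Define $r_k$ by $32T^2r_k^\alpha=\delta_k^{n+2}$. Then $r_0<1/2$ and $r_{k+1}=\kk_k^2r_k$. Also $\delta_k^{1+1/(2n)}\le\delta_{k+1}$. Let
\[
M_0:=\frac{\osc_{B_1}u}{\delta_0r_0},\qquad M_{k+1}:=e^{c_1N/\tau_k}M_k .
\]
We have $\sum_kN/\tau_k\le c\sqrt N/\alpha$ and $\log(1/(\delta_0r_0))\le c\sqrt N/\alpha$. Hence
\[
M_\infty:=\lim_kM_k\le e^{c\sqrt N/\alpha}\osc_{B_1}u .
\]
If $\bar c$ is large, the proviso in the theorem gives $4T^3M_\infty\le R$. Then \eqref{mult} shows that \eqref{close} holds at each step.

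Taking constant functions $\psi^\pm$, we see that $\mathcal E(M_0,r_0)\le\delta_0$. By Proposition \ref{decay} and induction, $\mathcal E(M_k,r_k)\le\delta_k$ for all $k$. In particular,
\[
\osc_{B_{r_k}(x_0)}u\le cM_\infty r_k\qquad\text{for all }k .
\]
Functions in $W^{1,1}$ are differentiable in the $L^1$ sense almost everywhere. So $|Du(x_0)|\le cM_\infty$ for a.e.\ $x_0\in B_{1/2}$, which gives \eqref{est}. \qed

\subsection{Proof of Theorem \ref{t1}}\label{pt1}
Let $c_*:=1/\bar c$, and fix $B_{\varrho_0}(x_0)\Subset\Omega$. By \eqref{below} there are $a<c_*(\alpha-\gamma)$ and arbitrarily large $R$ such that $N:=\RR_F(R)\le a^2\log^2R$. Set
\[
\varrho:=\min\big\{\varrho_0,\,(L(1+R)^\gamma)^{-1/\alpha}\big\}.
\]
Then \eqref{ass4} holds on $B_\varrho(x_0)$. The right-hand side of \eqref{est} is at most a constant times $R^{(\bar ca+\gamma)/\alpha}$, and the constant does not depend on $R$. The exponent is less than $1$, so this quantity is less than $R$ when $R$ is large. Theorem \ref{t4} shows that $u$ is Lipschitz near $x_0$.

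For the second assertion let $|Du|\le M$ on a ball $B\Subset\Omega$. Take a smooth cut-off $\eta$ supported in $\{|z|<3M\}$ and equal to $1$ for $|z|\le2M$. Take a smooth convex function $h$ with bounded Hessian, vanishing for $|z|\le M$, and with $D^2h\ge\mathbb I$ for $|z|\ge2M$. For large $\Lambda$, the integrand $\eta(z)F(x,z)+\Lambda h(z)$ has bounded, continuous and uniformly positive Hessian on $B\times\er^n$. Its $z$-gradient is $\alpha$-H\"older continuous in $x$, uniformly in $z$. Moreover, $u$ solves its Euler--Lagrange equation. Uniformly elliptic Schauder theory gives $u\in C^{1,\alpha}_\loc(B)$; see for instance \cite[Theorem 1]{DM2} with $p=q=2$. \qed

\section{Hinges}
For $\omega\in S^{n-1}$ let $\angle\omega$ be the angle between $\omega$ and $e_1$. A hinge vanishes on a cone and is very stiff outside a slightly larger one. Its ratio depends only logarithmically on the stiffness.

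\begin{lemma}\label{hinge}
Let $\Lambda\ge e$, $\vartheta\ge\pi/6$ and $\beta>0$, with $\vartheta+\beta\le\pi/3$. There is a smooth, convex, axisymmetric function $J\ge0$ on $\er^n$ such that:
\begin{itemize}
\item[\rm(a)] $J(z)=0$ if $z\cdot\omega\le0$ for all $\omega$ with $\angle\omega\le\vartheta+\beta$.
\item[\rm(b)] $D^2J=\mathbb H-\mathbb E$, where $0<\mathbb H\le c\Lambda\mathbb I$ has eigenvalue ratio at most $c(\log\Lambda/\beta)^2$, and $0\le\mathbb E\le c\Lambda^{-3}\mathbb I$.
\item[\rm(c)] $\displaystyle\frac\Lambda4\int_{\{\angle\omega\le\vartheta\}}\Big(z\cdot\omega-\frac1\Lambda\Big)_+\dd\omega\le\partial_1J(z)\le c\Lambda|z|$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $k:=4\log\Lambda/\beta$, and define on the sphere
\[
\rho_0(\omega):=e^{-k(\angle\omega-\vartheta)_+},\qquad\rho:=(\rho_0-\Lambda^{-4})_+ .
\]
Then $\rho\ge1/2$ where $\angle\omega\le\vartheta$, and $\rho=0$ where $\angle\omega\ge\vartheta+\beta$. In particular $\omega_1\ge1/2$ on the support of $\rho$. Set
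\[
J_0(z):=\frac\Lambda2\int_{S^{n-1}}(z\cdot\omega)_+^2\,\rho(\omega)\dd\omega .
\]
Let $J$ be the convolution of $J_0$ with a radial mollifier of radius $1/(3\Lambda)$ centred at $2e_1/(3\Lambda)$. For $y$ in the support of the mollifier and $\omega_1\ge1/2$ we have $0\le y\cdot\omega\le1/\Lambda$. This gives (a) and (c).

For $z\ne0$ we have $D^2J_0(z)=\Lambda\int_\Sigma\omega\otimes\omega\,\rho\dd\omega$, where $\Sigma$ is the hemisphere $\{z\cdot\omega>0\}$. Replacing $\rho$ by $\rho_0$ increases this matrix by at most $c\Lambda^{-3}\mathbb I$. We estimate the ratio of the new matrix. For $\omega'\in\Sigma$ let $\Sigma(\omega')$ be the part of $\Sigma$ within geodesic distance $1/k$ of $\omega'$. It contains a cap of radius $1/(2k)$, and $\rho_0\ge\rho_0(\omega')/e$ on it. So for every unit vector $\nu$,
\[
\int_{\Sigma(\omega')}(\omega\cdot\nu)^2\rho_0\dd\omega\ge c^{-1}k^{-n-1}\rho_0(\omega').
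\]
Integrating in $\omega'$ and using Fubini's theorem, we get
\[
\int_\Sigma(\omega\cdot\nu)^2\rho_0\dd\omega\ge c^{-1}k^{-2}\int_\Sigma\rho_0\dd\omega .
\]
The largest eigenvalue is at most $\Lambda\int_\Sigma\rho_0\dd\omega$, so the ratio is at most $ck^2$. Mollification preserves these bounds, and (b) follows.
\end{proof}

\section{Proof of Theorem \ref{t2} and Corollary \ref{cor}}
\subsection{Parameters}
We set
\[
\theta:=\frac{1+\alpha}{1-\alpha},\qquad q:=1+\theta^3,\qquad b:=\min\Big\{\frac{1-\alpha^2}{32},\frac1{\theta q}\Big\},
\]
\[
r_j:=e^{-\theta^j},\qquad\Lambda_j:=r_{j+2}^{-2\alpha/(1-\alpha)},\qquad
M_j:=\begin{cases}r_j^{-b}&\text{in case (i)},\\ e^{j^3}&\text{in case (ii)}.\end{cases}
\]
Let $J_j$ be the hinge with $\Lambda=\Lambda_j$ and $\vartheta=\beta=\pi/6$. Let $N_j:=c\log^2\Lambda_j$ be the bound on the ratio in Lemma \ref{hinge}(b), and let $Q_j:=M_{j+1}/M_{j-1}$. All indices below are assumed large, depending on $n$ and $\alpha$. In both cases we then have
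\begin{equation}\label{num}
12\sqrt{N_j}\,M_{j-1}\le M_j,\qquad Q_j\le r_j^{-\alpha/8},\qquad\Lambda_{j-1}\ge r_j^{-2\alpha},\qquad M_{j+1}\le r_j^{-1/q}.
\end{equation}

\subsection{The integrand}
Define
\[
K_j(z):=J_j(z-M_je_1)+J_j(-z-M_je_1),\qquad k_j(t):=\partial_1K_j(te_1).
\]
By Lemma \ref{hinge}, $K_j$ is even and vanishes for $|z|\le M_j/2$. Moreover
\begin{equation}\label{kj}
k_j=0\ \text{ on }[0,M_j],\qquad k_j(t)\ge\Lambda_j(t-M_j)/c-c\ \text{ for }t\ge M_j .
\end{equation}
Starting from a large even index $j_0$, let
\[
P_{j_0}(z):=|z|^2/2,\qquad P_{j+1}:=(P_j+K_j)^* .
\]
By induction, $P_j$ is smooth, even and axisymmetric, $P_j(0)=0$, and
\begin{equation}\label{Pj}
\Lambda_j^{-1}\mathbb I\le D^2P_j\le\Lambda_j\mathbb I,\qquad\RR_{P_j}\le N_j\quad\text{on }\er^n .
\end{equation}
Indeed, if \eqref{Pj} holds for $j$, then $\Lambda_j^{-1}\mathbb I\le D^2(P_j+K_j)\le c\Lambda_j\mathbb I\le\Lambda_{j+1}\mathbb I$. By Lemma \ref{hinge}(b), the ratio of $P_j+K_j$ is at most $N_j/(1-c\Lambda_j^{-2})\le\theta^2N_j=N_{j+1}$. The Legendre transform inverts the Hessian.

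\emph{Behaviour on the axis.} By symmetry $DP_j(te_1)=p_j(t)e_1$, where $p_j$ is odd and increasing, and $p_{j+1}=(p_j+k_j)^{-1}$. Let $y_j:=p_j(M_j)$. We claim that
\begin{equation}\label{yj}
M_j\le y_{j+1}\le M_j+cM_{j+1}/\Lambda_j\le2M_j .
\end{equation}
If $y_j\le M_{j+1}$, this follows from \eqref{kj}, \eqref{num} and the identity $(p_j+k_j)(y_{j+1})=M_{j+1}$. In turn \eqref{yj} gives $y_{j+1}\le M_{j+2}$. Since $y_{j_0}=M_{j_0}$, the claim follows by induction. By \eqref{kj}, the bound $y_j\le M_{j+1}$ also gives
\begin{equation}\label{stab}
p_{j+1}^{-1}=p_j=p_{j+2}\qquad\text{on }[0,M_j].
\end{equation}

\emph{Behaviour off the axis.} Let $j>j_0$ and $|z|\le M_{j-1}$, so that $|z|\le M_j/(4\sqrt{N_j})$. We estimate $|DP_j(z)|$. Since $P_j$ is even, we can assume $\partial_1P_j(z)\ge0$. Put $\Delta:=DP_j(z)-y_je_1$. By \eqref{angle},
\[
\frac{3M_j|\Delta|}{4\sqrt{N_j}}\le\Delta\cdot(z-M_je_1)\le\frac{M_j|\Delta|}{4\sqrt{N_j}}+M_jy_j .
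\]
Hence $|DP_j(z)|\le3\sqrt{N_j}\,y_j\le M_j/2$, by \eqref{yj} and \eqref{num}. So $DK_j(z)=0$ and $DK_{j+1}(DP_j(z))=0$. It follows that $DP_{j+1}(DP_j(z))=z$, and that $P_{j+2}=P_j$ on $B_{M_{j-1}}$.

The functions $P_j$ with even $j$ therefore stabilize on every ball. Their limit $G$ is smooth, even and axisymmetric, with $D^2G>0$. Those with odd $j$ stabilize to $G^*$. For $M_{j-1}\le|z|\le M_j$ we obtain
\begin{equation}\label{Gb}
\RR_G(z)\le N_{j+2},\qquad|DG(z)|\le M_{j+2},\qquad|DG^*(z)|\le M_{j+2}.
\end{equation}
In both cases $G(z)+G^*(z)\lesssim|z|^q$ for $|z|\ge1$. By duality $G(z)\gtrsim|z|^p$ there, with $p:=q/(q-1)$. In case (i), \eqref{Gb} gives
\[
\frac{\sqrt{\RR_G(z)}}{\log|z|}\le\frac{c\log\Lambda_{j+2}}{\log M_{j-1}}=\frac{2c\,\theta^5}{(1-\alpha)b}\,\alpha ,
\]
and the factor in front of $\alpha$ is bounded for $\alpha\le1/2$. In case (ii) we have $\log M_{j+2}/\log M_{j-1}\to1$ and $\log N_{j+2}/\log M_{j-1}\to0$. So $\RR_G(z)=|z|^{o(1)}$, and $G,G^*\le|z|^{2+o(1)}$, which gives $G(z)=|z|^{2+o(1)}$.

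\emph{The staircase.} Let $\mathcal G:=\{(t,s)\colon DG(te_1)=se_1\}$. By \eqref{stab}, this monotone curve passes through $(M_j,y_j)$ for even $j$, and through $(y_j,M_j)$ for odd $j$. Consider the segments
\[
I_j:=\{M_j\}\times[M_{j-1},M_{j+1}]\ \ (j\text{ even}),\qquad I_j:=[M_{j-1},M_{j+1}]\times\{M_j\}\ \ (j\text{ odd}).
\]
They form a connected staircase. The curve $\mathcal G$ can be parametrized by $t+s$, and both coordinates are nondecreasing and $1$-Lipschitz in this parameter. Let $(t_0,s_0)\in I_j$, and let $(t,s)\in\mathcal G$ be the point with $t+s=t_0+s_0$. By \eqref{yj}, $\mathcal G$ passes within distance $cM_{j+1}/\Lambda_{j-1}$ of both endpoints of $I_j$. Monotonicity then gives
\begin{equation}\label{stair}
|t-t_0|=|s-s_0|\le cM_{j+1}/\Lambda_{j-1}.
\end{equation}

\subsection{The minimizer}
All functions below depend only on $x=(x_1,x_2)$, and vectors lie in the span of $e_1,e_2$. Let $\Theta\colon\er\to\er$ be smooth, with $\Theta(t)=t$ for $|t|\le1$, $0\le\Theta'\le1$, and $\Theta'(t)=0$ for $|t|\ge2$. Let $\chi\in C_0^\infty(B_1)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Define
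\[
\varphi_j(x):=(M_{j+1}-M_{j-1})\,r_{j+1}\,\Theta\Big(\frac{x_i}{r_{j+1}}\Big)\chi\Big(\frac x{r_j}\Big),\qquad i=\begin{cases}1&j\text{ odd},\\2&j\text{ even}.\end{cases}
\]
For a large even index $j_1>j_0+1$ set
\[
u:=M_{j_1}x_1+\sum_{j\ge j_1,\ j\text{ odd}}\varphi_j,\qquad
\sigma:=M_{j_1-1}e_1+\sum_{j\ge j_1,\ j\text{ even}}(\partial_2\varphi_j,-\partial_1\varphi_j).
\]
Each $\varphi_j$ is linear on $B_{r_{j+1}}$ and vanishes outside $B_{r_j}$. Therefore, on the annulus $A_j:=\{r_{j+1}\le|x|\le r_j\}$,
\[
Du=t_0e_1+E_1,\qquad\sigma=s_0e_1+E_2,\qquad(t_0(x),s_0(x))\in I_j .
\]
Here one of $t_0,s_0$ equals $M_j$. The other equals $M_{j-1}+(M_{j+1}-M_{j-1})\Theta'(x_i/r_{j+1})\chi(x/r_j)$. The errors $E_1,E_2$ contain the derivative of $\chi$. Hence, for $l=1,2$,
\begin{equation}\label{err}
|E_l|\le cM_{j+1}\frac{r_{j+1}}{r_j},\qquad|DE_l|\le\frac{cM_{j+1}}{r_j},\qquad|Dt_0|+|Ds_0|\le\frac{cM_{j+1}}{r_{j+1}} .
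\end{equation}
The functions $t_0,s_0$ are continuous across the annuli.

By \eqref{num}, $|Du|+|\sigma|\le c|x|^{-1/q}$, and the same bound holds for the partial sums. So both series converge in $L^q$ (the first one together with its gradient), $u$ is H\"older continuous, and $\operatorname{div}\sigma=0$ in the sense of distributions. Also $|Du|\ge M_{j-1}/2$ on $A_j$, so $Du$ is unbounded near the origin.

\subsection{The coefficients}
Let $(t(x),s(x))\in\mathcal G$ be the point with $t+s=t_0+s_0$, and set
\[
\mathbf a:=Du/t,\qquad\mathbf b:=\sigma/s .
\]
On $A_j$ we have $t,s\ge M_{j-1}/2$ by \eqref{stair} and \eqref{num}. Write
\[
\mathbf a-e_1=\frac{E_1}t+\frac{t_0-t}t\,e_1 .
\]
By \eqref{err}, the first term is bounded by $cQ_jr_{j+1}/r_j$ and has Lipschitz constant at most $cQ_j^2/r_j$ on $A_j$. By \eqref{stair}, the second is bounded by $cQ_j/\Lambda_{j-1}$ and has Lipschitz constant at most $cQ_j/r_{j+1}$. Our parameters satisfy $(r_{j+1}/r_j)^{1-\alpha}=r_j^{2\alpha}$ and $\Lambda_{j-1}^{1-\alpha}=r_{j+1}^{-2\alpha}$. Interpolating, we get
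\[
\sup_{A_j}|\mathbf a-e_1|+[\mathbf a]_{0,\alpha;A_j}\le cQ_j^2r_j^\alpha\le cr_j^{\alpha/2}.
\]
The same holds for $\mathbf b$. These bounds are summable, and a segment meets each annulus in at most two intervals. So $\mathbf a,\mathbf b\in C^{0,\alpha}(B_{r_{j_1}})$, and both are as close to $e_1$ as we wish if $j_1$ is large.

Let $\cc:=\mathbf a\cdot\mathbf b$. Let $\bA$ be the matrix with rows $\mathbf b/\cc$, $(-\mathbf a_2,\mathbf a_1,0,\dots,0)$ and $e_3,\dots,e_n$. Then $\bA\mathbf a=e_1$ and $\cc\,\bA^{\mathsf T}e_1=\mathbf b$. With $F(x,z):=\cc(x)G(\bA(x)z)$ it follows that
\[
\partial_zF(x,Du)=\cc\,\bA^{\mathsf T}DG(te_1)=s\,\mathbf b=\sigma .
\]
The energy of $u$ is finite, because $Du\in L^q$. If $w\in u+W^{1,1}_0(B)$ has finite energy, then $w-u\in W^{1,p}_0(B)$. Since $\sigma\in L^q=L^{p'}$ is divergence free, convexity gives
\[
\mathcal F(w,B)\ge\mathcal F(u,B)+\int_B\sigma\cdot D(w-u)\dd x=\mathcal F(u,B).
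\]
So $u$ is a minimizer on the ball of $\er^n$ with radius $r_{j_1}$. Theorem \ref{t2} is proved. \qed

\subsection{Proof of Corollary \ref{cor}}
Theorem \ref{t1} shows that (b) implies (a). If (b) fails, then $\log^2(e+t)\lesssim\RR(t)$. The example in Theorem \ref{t2}(i) then satisfies $\RR_F\lesssim\RR$, and it satisfies \eqref{ass} by Remark \ref{modelok}. So (a) fails. \qed

\section{Proof of Theorem \ref{t3}}
We construct $G^*$ first. For $k\ge k_0$, with $k_0$ large, let
\[
d_k:=e^{-2^k},\qquad\Lambda_k:=d_k^{-5/4},\qquad a_k:=(1-d_k)e_1,\qquad\beta_k:=\frac{2^k}{\sqrt{\RR(e^{2^{k-4}})}}+\frac1{k^2}.
\]
By \eqref{osgood}, $\sum_k\beta_k<\infty$. So the angles $\vartheta_k:=\pi/6+2\sum_{i>k}\beta_i$ satisfy $\vartheta_k+\beta_k\le\pi/3$. Let $J_k$ be the hinge with parameters $\Lambda_k,\vartheta_k,\beta_k$. The open convex cones
\[
C_k:=\{\sigma\colon(\sigma-a_k)\cdot\omega<0\ \text{ whenever }\angle\omega\le\vartheta_k+\beta_k\}
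\]
contain the origin and increase with $k$. On $C:=\bigcup_kC_k$ define
\[
P(\sigma):=\frac{|\sigma|^2}2+\sum_{k\ge k_0}J_k(\sigma-a_k).
\]
The $k$-th term vanishes on $C_k$, so the sum is locally finite. Thus $P$ is smooth, $D^2P\ge\mathbb I$ and $P\ge P(0)=0$. In particular $|DP(\sigma)|\ge|\sigma|$.

We claim that
\begin{equation}\label{big}
\sigma\in C\setminus C_k,\quad k>k_0\qquad\Longrightarrow\qquad|DP(\sigma)|\ge e^{2^{k-4}} .
\end{equation}
Indeed, there is $\omega_0$ with $\angle\omega_0\le\vartheta_k+\beta_k$ and $(\sigma-a_k)\cdot\omega_0\ge0$. The cap of radius $\beta_k$ around $\omega_0$ lies in $\{\angle\omega\le\vartheta_{k-1}\}$. On at least half of it we have $(\sigma-a_k)\cdot\omega\ge0$, and therefore $(\sigma-a_{k-1})\cdot\omega\ge d_{k-1}/4\ge2/\Lambda_{k-1}$. All the hinges have $\partial_1J_i\ge0$, so Lemma \ref{hinge}(c) gives
\[
2|DP(\sigma)|\ge\partial_1P(\sigma)-\sigma_1\ge\Lambda_{k-1}d_{k-1}\beta_k^{n-1}/c\ge e^{2^{k-3}}k^{-2n}/c .
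\]
This proves \eqref{big}.

It follows that $|DP|\to\infty$ at $\partial C$ and at infinity. Hence $DP\colon C\to\er^n$ is a diffeomorphism. The function $G:=P^*$ is smooth on $\er^n$, with $D^2G>0$ and $G\ge G(0)=0$.

Let $z=DP(\sigma)$, with $\sigma\in C_{k+1}\setminus C_k$ and $k>k_0$. Only the hinges of index at most $k$ contribute to $D^2P(\sigma)$, and their errors $\mathbb E$ add up to at most $\mathbb I/2$. By Lemma \ref{hinge}(b) and \eqref{big},
\[
\RR_G(z)=\RR_P(\sigma)\le c\max_{i\le k}\Big(\frac{2^i}{\beta_i}\Big)^2\le c\RR(e^{2^{k-4}})\le c\RR(|z|).
\]
On $C_{k_0+1}$ the ratio is bounded. So $\RR_G(z)\lesssim\RR(|z|)$ everywhere.

For $0<s<1$ we have $se_1\in C$ and $DP(se_1)=f(s)e_1$. By \eqref{big}, $f(s)\to\infty$ as $s\to1$. If $1-d_k\le s<1-d_{k+1}$, Lemma \ref{hinge}(c) gives
\[
f(s)\le1+c\sum_{i\le k}\Lambda_id_i\le cd_k^{-1/4}\le c(1-s)^{-1/4}.
\]
Finally, let
\[
u(x):=\int_0^{x_1}f\Big(\frac1{1+t^2}\Big)\dd t .
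\]
Then $|Du|\le c(1+|x_1|^{-1/2})$, so $u\in C^{0,1/2}_\loc$, while $|Du|\to\infty$ as $x_1\to0$. The energy is locally finite, because $G(Du)\le DG(Du)\cdot Du\le|Du|$. The flux $(1+x_1^2)DG(Du)$ equals the constant vector $e_1$. By convexity, $u$ is a minimizer. \qed

\begin{remark}\label{last}
Let $\alpha\le1/2$. Suppose that \eqref{est} held with a constant of the form $C\exp(c'\sqrt N/\alpha)$, with $c'<1/c^*$ and $C$ independent of $N$. The argument of Section \ref{pt1}, with small $\gamma$, would then make the minimizer of Theorem \ref{t2}(i) Lipschitz. So the exponent in \eqref{est} is optimal up to a dimensional factor.
\end{remark}

\begin{remark}
The results above neither contain nor contradict those of \cite{DM2}. They show that the separate bounds on the eigenvalues and on the oscillation of $\partial_zF$ assumed there cannot be replaced by a power bound on the ratio together with \eqref{ass}. Two questions are left open. The constants $c_*$ and $c^*$ do not match. For the product model \eqref{product}, Theorems \ref{t1} and \ref{t3} leave out the rates between $\log^2t$ and \eqref{osgood}. Moreover, the integrand of Theorem \ref{t3} grows linearly along a ray, and we do not know whether superlinear growth allows faster rates for that model.
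\end{remark}

\end{document}
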